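\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ph}{\varphi}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Rot}{\mathrm{Rot}}

\title{Brownian Arnold diffusion on invariant sets of positive Lebesgue measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct nearly integrable Hamiltonian systems in which Arnold diffusion is a diffusion with respect to the Lebesgue measure. For all $d,\ell\ge1$ and $\eps>0$ there is a $C^\infty$ time-periodic perturbation of
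\[
\tfrac12\left(|I|^2+p^2\right),\qquad (I,p)\in\R^d\times\R,
\]
of size $\eps$ together with $\ell$ derivatives, which has an open invariant set $U$ with the following property. For every absolutely continuous distribution of initial conditions in $U$, the action $I(t)$ converges in the diffusive scaling to a nondegenerate $d$-dimensional Brownian motion. The volume of $U$ per unit cube of actions $I$ is at least $c\sqrt\eps$, which is the largest order allowed by KAM theory. The case $d=1$ has two and a half degrees of freedom, the smallest possible number. Open invariant sets with the same limit law exist for arbitrarily small perturbations of the rotor times the pendulum, next to the separatrices.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation: Arnold diffusion as a diffusion}

Perturb a convex integrable Hamiltonian by a smooth term of size $\eps$. KAM tori then fill each bounded region up to a set of measure $\OO(\sqrt\eps)$ \cite{Po,Bo}. With more than two degrees of freedom the tori do not confine the remaining orbits, and Arnold \cite{Ar} showed that their actions can travel a distance of order one.

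Chirikov \cite{Ch} predicted much more: for an initial condition picked at random in a resonant layer, the actions should move like a Brownian particle. Kaloshin, J.~Zhang and K.~Zhang \cite{KZZ} formulated this as a conjecture about the Lebesgue measure, for generic perturbations of the rotor times the pendulum. Guardia, Kaloshin, Mart\'in and Rold\'an \cite{GKMR} conjecture a similar mixed behaviour in the asteroid belt, with one set of positive measure carrying quasiperiodic motion and another carrying stochastic diffusion.

To our knowledge, this behaviour has not been established for any nearly integrable system to which KAM theory applies. The purpose of this paper is to prove that it occurs.

\subsection{Random models and invariant laminations}

Marco and Sauzin \cite{MS2} embedded a random walk in a Gevrey nearly integrable system. Castej\'on, Guardia and Kaloshin \cite{CGK} obtained a diffusion limit, away from resonances, for random compositions of nearly integrable cylinder maps. Through \cite{GKZ,KZZ} that model describes the dynamics on a normally hyperbolic lamination of the generalized Arnold example. The same programme is carried out for the restricted three-body problem in \cite{GKMR}, under hypotheses checked numerically. Paradela \cite{Pa} proves ergodicity of natural measures on laminations of this kind.

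In all these works the randomness comes from a Cantor set. The measures involved are carried by sets of zero volume.

\subsection{Results for the Lebesgue measure}

Three kinds of results concern sets of positive volume.
\begin{itemize}
\item Nearly integrable maps can have wandering domains \cite{MS2,LMS}. All points of such a domain drift together at a constant speed.
\item Nearly integrable systems can have positive metric entropy \cite{BT,BCI}. The chaotic sets constructed there are localized, and the actions on them are bounded.
\item Capi\'nski and Gidea \cite{CG} fix a finite time horizon and select the orbits which follow prescribed walks up to that time. This gives sets of positive volume with any desired Brownian limit. These sets depend on the horizon, and nothing is asserted about their orbits after it.
\end{itemize}
Here the system is fixed, the set is open and invariant, and the limit theorem holds as time tends to infinity.

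\subsection{Brownian sets}

Let $\T=\R/\Z$. We consider Hamiltonians which are $1$-periodic in time, in the variables
\[
(\theta,I)\in\T^d\times\R^d,\qquad z=(q,p)\in\T\times\R .
\]
Let $U$ be a nonempty open set, invariant under the time one map and under integer translations of $I$. We call $U$ a \emph{Brownian set} with covariance $\Gamma$ if $\Gamma$ is a positive definite matrix and the following holds. For every absolutely continuous probability distribution of initial conditions in $U$, the processes
\[
s\longmapsto \frac{I(\lambda s)-I(0)}{\sqrt\lambda}
\]
converge in law in $C([0,\infty),\R^d)$, as $\lambda\to\infty$, to the centred Brownian motion with covariance matrix $\Gamma$. We denote by $|U|$ the Lebesgue measure of $U\cap\{I\in[0,1)^d\}$.

\section{The setting and statement of the main result}

We measure perturbations by
\[
|f|_\ell=\max_{j+|k|\le\ell}\ \sup\ (1+|I|)^{-j}\,\bigl|\partial_t^j\partial^k f\bigr|,
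\]
where $\partial^k$ stands for derivatives in $(\theta,I,q,p)$. The weight affects only time derivatives, and reflects the fact that $\theta$ moves with speed $|I|$. On a bounded domain of actions this is equivalent to the usual $C^\ell$ norm. If $|f|_\ell\le\eps$, the time one map of $\frac12(|I|^2+p^2)+f$ is $\OO(\eps)$-close in $C^{\ell-1}$ to the integrable twist map, uniformly on the whole phase space.

Throughout, $d\ge1$ is fixed and $\Gamma$ is a positive definite $d\times d$ matrix depending only on $d$. It is defined in Proposition \ref{prop:surface}.

\begin{thm}\label{thm:main}
For every $\ell\ge1$ there is $c>0$ with the following property. For every $\eps\in(0,1)$ there are a $C^\infty$ function $f_\eps$ with $|f_\eps|_\ell\le\eps$ and a number $D_\eps>0$ such that
\[
H_\eps=\tfrac12\left(|I|^2+p^2\right)+f_\eps(\theta,I,q,p,t)
\]
has a Brownian set $U_\eps\subset\{|p|\le\sqrt\eps\}$ with covariance $D_\eps\Gamma$. Moreover:
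\begin{enumerate}
\item $|U_\eps|\ge c\sqrt\eps$.
\item Let the initial condition be uniformly distributed in $U_\eps\cap\{I\in[0,1)^d\}$. As $\eps\to0$, the process $s\mapsto I(s/D_\eps)-I(0)$ converges in law to the centred Brownian motion with covariance $\Gamma$.
\item Lebesgue almost every orbit in $U_\eps$ has a positive Lyapunov exponent. For each $y\in\R^d$, almost every orbit in $U_\eps$ satisfies
\[
\limsup_{t\to\infty}\frac{y\cdot I(t)}{\sqrt{2t\log\log t}}=\sqrt{D_\eps\; y\cdot\Gamma y}.
\]
\end{enumerate}
\end{thm}

We deduce this from a statement about $d$ rotors coupled to a smooth Hamiltonian $P(z,t)$, $1$-periodic in $t$, with complete flow $\Phi_P^t$. Assume:
\begin{itemize}
\item[{\bf [H]}] (\emph{periodic disc}) There are an open topological disc $\Delta$ and an integer $K\ge1$ such that $\Phi_P^K$ is the identity on $\Delta$ and the discs $\Phi^i_P(\Delta)$, $0\le i<K$, are disjoint. Their total area $\fa=K\operatorname{area}(\Delta)$ is at most $1$.
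\end{itemize}

\begin{thm}\label{thm:disc}
There is $c_d>0$, depending only on $d$, with the following property. If $P$ satisfies {\bf [H]}, then for all $\ell\ge1$ and $\delta>0$ there is a $C^\infty$ function $f$ with $|f|_\ell\le\delta$ such that $\frac12|I|^2+P+f$ has a Brownian set $U\subset\{z\in\bigcup_i\Phi_P^i(\Delta)\}$ with covariance $D\Gamma$, $D>0$, and
\[
|U|\ge c_d\,\fa .
\]
Item 3 of Theorem \ref{thm:main} holds for $U$, and item 2 holds as $\delta\to0$.
\end{thm}

\begin{cor}\label{cor:pendulum}
For all $\ell\ge1$ and $\delta>0$, the a priori unstable Hamiltonian
\[
\tfrac12|I|^2+\tfrac12p^2+(\cos2\pi q-1)
\]
has a $C^\infty$ perturbation $f$, with $|f|_\ell\le\delta$, which possesses a Brownian set. This set can be placed in any given neighbourhood of the separatrices.
\end{cor}

\paragraph{Remarks}
\begin{itemize}
\item For large $\ell$ the order $\sqrt\eps$ is optimal. Almost every orbit of a Brownian set is unbounded, so up to a null set it lies in the complement of the KAM tori.
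\item For large $\ell$ the number of degrees of freedom is optimal. Without the pair $(q,p)$ and with $d=1$, invariant curves bound the action.
\item Item 2 is the type of limit studied in \cite{CGK,KZZ,GKMR}: space is not rescaled and the actions move by an amount of order one. Here the initial measure is the Lebesgue measure on an invariant set, and the process is not stopped at resonances.
\item We do not prove the conjecture of \cite{KZZ}. Our perturbations are specially built, and we make no claim about generic or analytic ones. Nor do we obtain the conjectured time scale $\eps^{-2}\log(1/\eps)$.
\end{itemize}

\section{Strategy of the proof}

\subsection{The kicked model}

For the form $dX\wedge dY$ we write Hamilton's equations as $\dot X=\partial_YG$, $\dot Y=-\partial_XG$. The time one map of a possibly time-dependent Hamiltonian $G$ is denoted by $[G]$.

The \emph{model space} is $\R^2\times\T^d\times\R^d$, with coordinates $(x,\ph,r)$, $x=(X,Y)$, and form $dX\wedge dY+d\ph\wedge dr$. Put
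\[
T(x,\ph,r)=(x,\ph+r,r).
\]
A \emph{kick} is a map $[G]$, where $G=G_t(x,\ph)$ is smooth, compactly supported and independent of $r$. Kicks need not be small, and a composition of kicks is a kick.

We first show that every product $Tg_m\cdots Tg_1$, where the $g_i$ are kicks, is exactly a rescaled return map of a nearly integrable system. The variable $z$ serves both as the model variable $x$ and as a clock which triggers the kicks.

The use of a clock goes back to Herman's synchronization method \cite{MS1}. The approximation of symplectic maps by products of shears is due to Turaev \cite{Tu} and Berger--Turaev \cite{BT,BT2}. In a non-conservative setting, exact renormalizations are obtained in \cite{BGH}. We approximate with an error smaller than any prescribed power of the cost, so that the error can be removed afterwards.

\subsection{An invariant tube}

We then need a product of kicks and twists in which a chaotic variable drives $r$. There are two obstacles.

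A kick which depends on $x$ also acts on $x$. Over a Cantor set this reaction can be avoided by making the dependence locally constant, but over a connected open set it cannot. In addition, $T$ winds every connected set extended in $r$ around the angle $\ph$, and this winding accumulates.

We use a tube around a surface $\Sigma$ of genus $d$, immersed in the $x$-plane. Along its core, $\ph$ and $r$ are functions on $\Sigma$ which locally depend on a single variable. The reaction can then be computed exactly and absorbed in the parametrization of the tube. The winding is undone by carrying a hole of the surface once around each handle. The return map becomes $S\times\mathrm{id}$, where $S$ is a smoothed pseudo-Anosov map, and $r$ records the displacement in a $\Z^d$-cover of $\Sigma$. The limit theorems for this displacement are classical.

\subsection{Plan of the paper}

Section \ref{sec:realization} realizes the kicked model. Section \ref{sec:tube} constructs the tube and proves the main results. The map $S$ is built in Appendix \ref{app:surface}. Appendix \ref{app:aux} contains two auxiliary lemmas.

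\section{The Realization Theorem}\label{sec:realization}

Let $B_\rho\subset\R^2$ be the open disc of radius $\rho$ centred at the origin.

\begin{thm}\label{thm:realization}
Let $g_1,\dots,g_m$ be kicks whose Hamiltonians are supported over $B_\rho$, $\rho\ge1$, and let $P$ satisfy {\bf [H]}. There is an integer $J\ge1$ with $J^2\le C(m,\rho)/\fa$ and the following property. For all $\ell\ge1$ and $\delta>0$ there are a smooth $f$ with $|f|_\ell\le\delta$, an integer $N\ge1/\delta$, and an embedding $\iota:B_\rho\to\Delta$ with constant Jacobian $A=(J^2KN)^{-1}$, such that the time one map $F$ of $\frac12|I|^2+P+f$ satisfies:
\begin{enumerate}
\item $F$ commutes with integer translations of $I$.
\item The set $\mathcal W=\{z\in\iota(B_\rho)\}$ is invariant under $F^{mKN}$, and the sets $F^i(\mathcal W)$, $0\le i<mKN$, are disjoint.
\item The map $\pi(\iota(x),\theta,I)=(x,J\theta,JKN\,I)$ satisfies
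\[
\pi\circ F^{mKN}=Tg_m\cdots Tg_1\circ\pi\quad\text{on }\mathcal W.
\]
\item Orbits starting in $\mathcal W$ satisfy $|I(t)-I(0)|\le C/(JKN)$ for $0\le t\le mKN$, where $C$ depends only on the kicks.
\end{enumerate}
\end{thm}

\subsection{Products of shears}

Let $n$ be a large integer. For Hamiltonians $G_t(x,\ph)$, $t\in[0,1]$, depending on $n$, we write $G=\OO(n^{-k})$ if
\begin{equation}\label{eq:O}
\sup\bigl|\partial_t^j\partial_{x,\ph}^\alpha G\bigr|\le C_{j,\alpha}\,n^{j-k}\qquad\text{for all } j,\alpha,
\end{equation}
with constants independent of $n$. When we concatenate Hamiltonians, we reparametrize time so that each piece vanishes near its end times. A concatenation of two Hamiltonians $\OO(n^{-k})$, or of $n$ autonomous Hamiltonians $\OO(n^{-k-1})$, is $\OO(n^{-k})$. Its time average is the sum of the time averages of the pieces.

Let $\Omega$ be the clockwise rotation of the $x$-plane by $2\pi/n$. Then $X\circ\Omega^j=x\cdot\mathbf e_j$, where $\mathbf e_j=(\cos\frac{2\pi j}n,\sin\frac{2\pi j}n)$. Fix an autonomous Hamiltonian $E=\OO(n^{-2})$. For functions $h_j=h_j(X,\ph)$, $0\le j<n$, which do not depend on $Y$, put
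\[
\Pi(h)=\Omega[E][h_{n-1}]\cdots\Omega[E][h_0].
\]

\begin{lem}\label{lem:shears}
Let $G=\OO(n^{-1})$. For all $k\ge1$ and $\rho>0$ there are functions $h_j(X,\ph)=\OO(n^{-2})$ and a Hamiltonian $Q=\OO(n^{-k})$, supported over $B_{\rho+1}$, such that for large $n$
\[
[G]=[Q]\circ\Pi(h)\quad\text{over }B_\rho .
\]
\end{lem}

\begin{proof}
Since $\Omega^n=\mathrm{id}$, the map $\Pi(h)$ is the ordered product of the maps $[E\circ\Omega^j][h_j\circ\Omega^j]$. All partial products differ from the identity by $\OO(n^{-1})$, together with their derivatives.

We use induction on $k$, for all $\rho$ at once. For $k=1$ take $h=0$. The map $[G]\Pi(0)^{-1}$ is generated by a concatenation of size $\OO(n^{-1})$. Multiply this Hamiltonian by a cutoff which equals $1$ on $B_{\rho+1/2}$ and is supported in $B_{\rho+1}$.

Now let $h,Q$ be given by the statement for $k$ and $\rho+2$, and let $\bar Q$ be the time average of $Q$. Lemma \ref{lem:ridge} gives functions $\hat h_j(X,\ph)=\OO(n^{-k-1})$ with
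\[
\sum_j\hat h_j\circ\Omega^j=\bar Q+\OO(n^{-k-1})\quad\text{over }B_{\rho+3}.
\]
Functions of $(X,\ph)$ Poisson commute, so $[h_j+\hat h_j]=[h_j][\hat h_j]$. In the product $\Pi(h+\hat h)$, move all the factors $[\hat h_j\circ\Omega^j]$ to the left. This conjugates each of them by a partial product of $\Pi(h)$, and so changes its Hamiltonian by $\OO(n^{-k-2})$. Hence
\[
\Pi(h+\hat h)=[H]\,\Pi(h),\qquad H=\OO(n^{-k}),
\]
and $\bar H=\bar Q+\OO(n^{-k-1})$ over $B_{\rho+3}$.

Over $B_\rho$ we now have $[G]=[Q][H]^{-1}\Pi(h+\hat h)$. The map $[Q][H]^{-1}$ is generated by a concatenation of size $\OO(n^{-k})$ with average $\bar Q-\bar H$. By Lemma \ref{lem:average} it is also generated by a Hamiltonian $\bar Q-\bar H+\OO(n^{-2k})$, which is $\OO(n^{-k-1})$ over $B_{\rho+3}$. Cutting it off as before completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:realization}}

\paragraph{Step 1: reduction.}
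Let $H'(z,\theta,I,t)$ be $1$-periodic in $t$ and supported over a fixed compact subset of $\Delta$. Define
\[
f(\Phi^t_P(z),\theta,I,t)=K^{-1}H'(z,\theta,I,t/K),\qquad z\in\Delta,\ t\in\R/K\Z,
\]
where the last argument of $f$ is read modulo $1$, and put $f=0$ elsewhere. By {\bf [H]} this is a well defined smooth function, and $|f|_\ell\le C|H'|_\ell$. In the frame moving with $\Phi_P^t$, and with time divided by $K$, the Hamiltonian becomes
\[
\tfrac K2|I|^2+H'.
\]
Its time one map is $F^K$. We work with this Hamiltonian from now on.

Choose a relatively compact annulus in $\Delta$ with symplectic coordinates $(\xi,\eta)\in\T\times(-2\eta_0,2\eta_0)$, where $\eta_0=\fa/(8K)$. Put $\Lambda=4(\rho+2)$, and let $J$ be the least integer with
\begin{equation}\label{eq:J}
J^2K\eta_0\ge4m\Lambda\rho .
\end{equation}
Since $\fa\le1$, we have $J^2\le128\,m\Lambda\rho/\fa$. Finally put
\[
\varsigma=n^{-3},\qquad\kappa=n^{-3\ell},\qquad N=n^b,\qquad b=3\ell^2+6\ell+2 .
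\]
Implied constants below may depend on everything except $n$.

\paragraph{Step 2: the clock.}
We define a function $\CC(\xi,\eta)$, invariant under $\xi\mapsto\xi+1/m$. We then multiply it by a fixed cutoff in $\eta$, equal to $1$ for $|\eta|\le\eta_0$. On the \emph{block} $0\le\xi\le1/m$ it equals $\kappa\eta$, except in $n^2$ boxes and in one slow zone.

Fix a smooth function $\Psi(\xi,\eta)$ on $\R^2$, equal to $\eta$ outside a compact subset of $(-\frac12,\frac12)^2$, with exactly two critical points: a local maximum, and a saddle at the level $0$. Assume that $\Psi$ is a quadratic polynomial near the saddle. For small $e>0$, the unbounded component of $\{\Psi=e\}$ passes near the saddle. The time of flight along it from $\xi=-1$ to $\xi=1$ is
\[
\tau(e)=-\gamma\log e+\tau_0(e),
\]
where $\gamma>0$ and $\tau_0$ is smooth up to $e=0$. Indeed, the flow is linear near the saddle, and the rest of the passage is regular.

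Let $\xi_1,\dots,\xi_{n^2}$ divide $(0,\frac1{2m})$ into equal parts. In the \emph{box} $|\xi-\xi_j|\le\varsigma$ put
\[
\CC=\kappa\varsigma\left(\Psi\Bigl(\frac{\xi-\xi_j}\varsigma,\ e+\frac\eta\varsigma\Bigr)-e\right).
\]
The number $e$ is determined by
\begin{equation}\label{eq:e}
-\Lambda^2A\kappa^{-2}\,\tau'(e)=\sin(2\pi/n).
\end{equation}
This equation has a solution $e\asymp nA\kappa^{-2}$, because $nA\kappa^{-2}\to0$. The orbit at the level $\CC=0$ crosses the first half of the block in a time at most $\kappa^{-1}+n^2\varsigma\kappa^{-1}\tau(e)=\OO(\kappa^{-1})$.

The \emph{slow zone} is the second half of the block. Fix a smooth function $w_0$ on it, with values in $[0,1]$, equal to $1$ near the ends and to $0$ on an interval of length $\frac1{4m}$. Put
\[
\CC=\kappa\,w(\xi)\,\eta,\qquad w=w_*+(1-w_*)w_0 .
\]
The crossing time $\int d\xi/(\kappa w)$ does not depend on the level of $\CC$. It increases continuously from $\OO(\kappa^{-1})$ to infinity as $w_*$ decreases from $1$ to $0$. Choose $w_*$ so that the orbit at the level $0$ crosses the whole block in time exactly $N$. Then
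\begin{equation}\label{eq:speed}
\kappa w\ge\frac1{4mN}.
\end{equation}

\paragraph{Step 3: the gates.}
The boxes leave $n^2+1$ gaps, of length $\asymp n^{-2}$, in the first half of the block. Start the orbit at the level $0$ in the middle of the first gap at time $t_0=0$. Choose integer times $t_j=\OO(\kappa^{-1})$, $0\le j\le n^2$, at which it is at a point $(\xi^j,0)$ within $\kappa$ of the middle of the $j$-th gap. We call this point a \emph{gate}. Near it define $x=(X,Y)$ by
\[
\xi=\xi^j+\kappa X/\Lambda,\qquad \CC=\kappa\eta=\Lambda AY .
\]
Then $d\xi\wedge d\eta=A\,dX\wedge dY$. The gates of the other blocks are defined by translation, and $\iota$ is the chart of the first gate of the first block.

For bounded $x$, the flow of $\CC$ over the time $t_{j+1}-t_j$ is given in these charts by
\[
\mathsf P(X,Y)=(X+\varpi(Y),Y),\qquad
\varpi(Y)=-\frac{\Lambda\varsigma}\kappa\left(\tau\Bigl(e+\frac{\Lambda AY}{\kappa\varsigma}\Bigr)-\tau(e)\right).
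\]
By \eqref{eq:e}, $\varpi'(0)=\sin(2\pi/n)$. Also $\Lambda A/(\kappa\varsigma e)\asymp\kappa/(n\varsigma)\le1/n$. Hence, for $i\ge2$ and bounded $Y$,
\[
|\varpi^{(i)}(Y)|\le C_i\,\frac\varsigma\kappa\Bigl(\frac\kappa{n\varsigma}\Bigr)^{i}\le C_i\,n^{-2}.
\]
Let $\mathsf L(X,Y)=(X,Y-\tan(\pi/n)X)$. This map is generated by a function of $X$. If $\varpi$ were equal to its linear part, then $\mathsf{LPL}$ would be exactly $\Omega$. Therefore, over $B_{\rho+1}$,
\begin{equation}\label{eq:LPL}
\mathsf{LPL}=\Omega[E]
\end{equation}
for a compactly supported autonomous Hamiltonian $E=\OO(n^{-2})$.

The passage from the last gate of a block to the first gate of the next one is the identity on $B_\rho$. Here the cutoff in $\eta$ plays no role, since in the slow zone $|\eta|\le4mN\Lambda A\rho\le\eta_0$ by \eqref{eq:speed} and \eqref{eq:J}.

\paragraph{Step 4: insertion of the kicks.}
In the $i$-th block measure time from its first gate, and put
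\[
\ph=J(\theta-KtI),\qquad r=JKN\,I.
\]
These quantities are constant along the flow of $\frac K2|I|^2$, and $d\theta\wedge dI=A\,d\ph\wedge dr$. On passing to the next block, $\ph$ is replaced by $\ph+r$. This is the map $T$.

Divide the time interval of the Hamiltonian of $g_i$ into $n$ equal parts. This writes $g_i$ as a product of $n$ maps $[G]$ with $G=\OO(n^{-1})$, each preserving $\{x\in B_\rho\}$. Apply Lemma \ref{lem:shears} to each of them, with $k=b\ell+1$, and use \eqref{eq:LPL}. Over $B_\rho$ we obtain
\[
g_i=\mathsf K_{n^2}\,\mathsf P\,\mathsf K_{n^2-1}\cdots\mathsf P\,\mathsf K_0 ,
\]
where each $\mathsf K_j$ is a product of at most four maps of the types $\mathsf L$, $[h]$ and $[Q]$. For large $n$, all intermediate points lie over $B_{\rho+1}$.

We realize $\mathsf K_j$ at the $j$-th gate. Multiply the Hamiltonian of each factor by $A$ and substitute $\ph=J(\theta-Kt_jI)$. The Hamiltonians of the factors $[Q]$ already have compact support in $x$. The others depend only on $(X,\ph)$, and we multiply them by $\chi_1(X)\chi_2(\eta)$. Here $\chi_1=1$ for $|X|\le\rho+1$ and is supported in $|X|<\rho+2$. The function $\chi_2$ does not depend on $n$, equals $1$ near $0$, and is supported in $|\eta|<\eta_0$. Concatenate the factors at each gate, sum over all gates of all blocks, and call the result $k_t$.

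Let $\Phi_0^t$ be the flow of $\frac K2|I|^2+\CC$, and put
\[
H'=\CC+k_t\circ\Phi_0^{-t},\qquad0\le t\le1 .
\]
Since $k_t$ vanishes near $t=0$ and $t=1$, this extends to a smooth $1$-periodic function. The time one map is $\Phi_0^1\circ[k]$.

The part of $k$ belonging to a gate is supported in $|\xi-\xi^j|<\kappa/4$, and near a gate $\xi$ advances by $\kappa$ per unit of time. So an orbit from $\mathcal W$ meets this support exactly once in each turn around the annulus, at the intended time. This proves items 2 and 3. During the $i$-th block, $r$ stays within $\OO(n^{-1})$ of its values along the flow generating $g_i$. This gives item 4.

Locally, $f$ depends on $(\theta,I)$ only through an expression $\theta-t'I$, where $t'$ is congruent modulo $1$ to the original time $t$. Hence $f$ is invariant under $(\theta,I)\mapsto(\theta+tl,I+l)$ for $l\in\Z^d$. This gives item 1.

\paragraph{Step 5: estimates.}
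The clock satisfies $|\CC|_\ell=\OO(\kappa\varsigma^{1-\ell})=\OO(n^{-3})$. On the support of $k$, and for $0\le t\le 1$,
\[
\Phi_0^t(\xi,\eta,\theta,I)=(\xi+\kappa t,\eta,\theta+KtI,I).
\]
In the terms coming from $\mathsf L$ and $[h]$, each derivative in $\xi,\eta,\theta$ or $I$ costs a factor $\OO(\kappa^{-1})$, because $t_j=\OO(\kappa^{-1})$. Each derivative in $t$ costs $\OO(n(1+|I|))$. These terms have norm $\OO(A\kappa^{-\ell})=\OO(n^{3\ell^2-b})$.

The terms coming from $[Q]$ also depend on $Y$, and a derivative in $\eta$ costs $\kappa/(\Lambda A)=\OO(N)$. They have norm $\OO(N^\ell n^{-b\ell-1})=\OO(n^{-1})$.

Different gates have disjoint supports. Thus $|H'|_\ell\to0$ as $n\to\infty$, and the theorem follows by taking $n$ large. \qed

\section{Analysis of the kicked model}\label{sec:tube}

\subsection{The surface and its map}

Take two thin round annuli $\mathcal A,\mathcal B$ in the plane whose intersection consists of two curvilinear squares. Glue them along one of the squares only, and call it the \emph{junction}. The other square has two preimages: the \emph{underpass} in $\mathcal A$ and the \emph{overpass} in $\mathcal B$. The junction and the overpass divide the rest of $\mathcal B$ into an \emph{outer arm}, lying outside $\mathcal A$, and an \emph{inner arm}. We call the glued surface a \emph{handle}.

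The core circle $a$ of $\mathcal A$ divides $\mathcal A$ into an inner and an outer half. Parametrize $a$ by $\T$, so that it meets the underpass near $\frac14$ and the junction near $\frac34$. On $a$ we mark two points and two arcs:
\[
w=0,\qquad\bar w=\tfrac12,\qquad a^+=[0,\tfrac12],\qquad a^-=[\tfrac12,1].
\]

Join $d$ disjoint handles in a row by $d-1$ planar bands, attached to the outer arms close to the overpasses, and round the corners. We obtain a compact surface $\Sigma$ of genus $d$ with one boundary component, and an immersion $j:\Sigma\to\R^2$. The only double points of $j$ are those of the overpasses and underpasses. Put $\omega=j^*(dX\wedge dY)$, and let $\Sigma^\circ$ be the interior of $\Sigma$. An index $i$ refers to the $i$-th handle.

Let $\wt\Sigma$ be the $\Z^d$-cover of $\Sigma$ defined by counting, with signs, the passages through the $d$ outer arms. A function $R:\wt\Sigma\to\R^d$ is \emph{equivariant} if the deck transformation $l\in\Z^d$ adds $l$ to it. The endpoint of a compactly supported isotopy of $\Sigma^\circ$ is always lifted to $\wt\Sigma$ by lifting the isotopy. This is the lift which is the identity near the boundary.

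\begin{prop}\label{prop:surface}
There are a compactly supported Hamiltonian diffeomorphism $S$ of $\Sigma^\circ$ and a nonempty invariant open set $V$, with $\ol V\subset\Sigma^\circ\setminus\bigcup_ia_i^-$, such that:
\begin{enumerate}
\item On $\ol V$, and on its preimage in $\wt\Sigma$, we have $S=S_2S_1$. Here $S_1$ and $S_2$ are generated by Hamiltonians with compact support in $\Sigma^\circ\setminus\{w_1,\dots,w_d\}$ and in $\Sigma^\circ\setminus\{\bar w_1,\dots,\bar w_d\}$ respectively, and $S_1(\ol V)$ is disjoint from the arcs $a_i^+$.
\item Let $R$ be continuous and equivariant, and put $Z_k=R\circ S^k-R$, a function on $\Sigma$. There is a positive definite matrix $\Gamma$ such that, for every absolutely continuous probability measure on $V$, the process $\lambda^{-1/2}Z_{\lfloor\lambda s\rfloor}$ converges in law to the centred Brownian motion with covariance $\Gamma$. For each $y\in\R^d$, almost everywhere on $V$,
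\[
\limsup_{k\to\infty}\ \frac{y\cdot Z_k}{\sqrt{2k\log\log k}}=\sqrt{y\cdot\Gamma y}.
\]
\item Almost every point of $V$ has a positive Lyapunov exponent.
\end{enumerate}
\end{prop}

This is proved in Appendix \ref{app:surface}. Let $\wt V\subset\wt\Sigma$ be the preimage of $V$, and put
\[
\mathcal D=\left\{(u,v)\in\R^d\times\R^d:\ |u|_\infty,|v|_\infty<\tfrac1{20}\right\}.
\]

\begin{thm}\label{thm:tube}
There are kicks $g_1,\dots,g_m$ and an embedding $\Theta$ of $\wt V\times\mathcal D$ into the model space, smooth up to the boundary and with constant Jacobian, such that
\[
Tg_m\cdots Tg_1\circ\Theta=\Theta\circ(S\times\mathrm{id}).
\]
The embedding $\Theta$ conjugates the deck transformations to the integer translations of $r$. Its $r$-component is $R(\sigma)+v$, with $R$ smooth and equivariant.
\end{thm}

In the proof we use the form $dX\wedge dY+\mu\,d\ph\wedge dr$, where $\mu>0$ is small and is chosen last. This makes no difference: dividing $x$ by $\sqrt\mu$ gives a multiple of the standard form, preserves $T$, and takes kicks to kicks.

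\subsection{Profiles and their tubes}

Let $\Sigma_*\subset\Sigma^\circ$ be open. A \emph{wall} is a strip, closed in $\Sigma_*$, together with a submersion $\zeta$ onto an interval whose fibres are the arcs running along the strip. A collection of smooth functions is \emph{layered} if there are finitely many disjoint walls such that all the functions are locally constant off the walls and depend only on $\zeta$ in each wall. Primes denote derivatives in $\zeta$, extended by zero off the walls.

In a wall we can locally write $\omega=d\zeta\wedge dy$. The vector field $\partial_y$ does not depend on the choice of $y$. We write $\sigma+\psi\,\partial_y$ for the image of $\sigma$ under its time $\psi$ map. This displacement preserves all the layered functions.

A \emph{profile} is a layered pair $(\Phi,R)$, where $\Phi:\Sigma_*\to\T^d$ and $R$ is an equivariant function on the preimage of $\Sigma_*$, such that modulo $1$
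\begin{equation}\label{eq:floors}
(\Phi_i,R_i)=
\begin{cases}
(\frac12,0)&\text{on the $i$-th overpass},\\
(0,0)&\text{on the $i$-th underpass}.
\end{cases}
\end{equation}
Its \emph{tube} is the map
\[
\Theta_{\Phi,R}(\sigma,u,v)=\Bigl(j\bigl(\sigma+\mu(R'\cdot u-\Phi'\cdot v)\,\partial_y\bigr),\ \Phi(\sigma)+u,\ R(\sigma)+v\Bigr).
\]
We consider it for $|u|_\infty,|v|_\infty<\frac14$ and for $\sigma$ over a given compact subset of $\Sigma_*$. It is defined there when $\mu$ is small.

The tube is a symplectic embedding for the form $\omega+\mu\,du\wedge dv$. Indeed, in a wall the pullback of the symplectic form is
\[
d\zeta\wedge\bigl(dy+\mu R'\cdot du-\mu\Phi'\cdot dv\bigr)+\mu\,(\Phi'd\zeta+du)\wedge(R'd\zeta+dv),
\]
and the mixed terms cancel. For injectivity, note that by \eqref{eq:floors}
\begin{equation}\label{eq:inj}
(\sigma,\ph)\mapsto(j(\sigma),\ph)\ \text{ is injective on }\ \bigl\{|\ph-\Phi(\sigma)|_\infty<\tfrac14\bigr\}.
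\end{equation}
So the image point determines the displaced point of $\Sigma_*$. This determines $u$, then $v$ and the sheet of the cover, and finally $\sigma$.

By \eqref{eq:inj}, a Hamiltonian $G(\sigma,\ph)$ on the set appearing there defines a kick, once it is cut off outside a compact set containing the orbits under consideration. We use three operations.

\emph{The twist.} Since $R'\cdot(u+v)-(\Phi+R)'\cdot v=R'\cdot u-\Phi'\cdot v$,
\begin{equation}\label{eq:twist}
T\,\Theta_{\Phi,R}(\sigma,u,v)=\Theta_{\Phi+R,R}(\sigma,u+v,v).
\end{equation}

\emph{Motions off the walls.} Let $G=G_t(\sigma)$ have compact support in $\Sigma_*$, disjoint from the supports of $d\Phi$ and $dR$. The corresponding kick acts by
\begin{equation}\label{eq:motion}
\Theta_{\Phi,R}(\sigma,u,v)\longmapsto\Theta_{\Phi,R}([G]\sigma,u,v).
\end{equation}

\emph{Focusing kicks.} Let $B:\Sigma_*\to\R^d$ and $\gamma:\Sigma_*\to\R$ be layered together with $(\Phi,R)$, and suppose that $(\Phi,R+B)$ is a profile. Take
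\[
G=\mu\left(|u|^2-B\cdot u-\gamma\right),\qquad u=\ph-\Phi(\sigma).
\]
Along its flow $\zeta$, $\ph$ and $u$ are constant, and
\[
\dot r=B-2u,\qquad\dot y=\mu\left(2\Phi'\cdot u+B'\cdot u-B\cdot\Phi'+\gamma'\right).
\]
Therefore this kick acts by
\begin{equation}\label{eq:focus}
\Theta_{\Phi,R}(\sigma,u,v)\longmapsto\Theta_{\Phi,R+B}\bigl(\sigma+\mu(\gamma'-B\cdot\Phi')\,\partial_y,\ u,\ v-2u\bigr).
\end{equation}

\begin{lem}[Double step]\label{lem:double}
Let $(\Phi,R)$ and $(\Phi+\Xi,R+\Upsilon)$ be profiles, where $\Xi,\Upsilon:\Sigma_*\to\R^d$ are layered together with $(\Phi,R)$. Assume that
\begin{equation}\label{eq:exact}
\Upsilon\cdot d\Phi-\Xi\cdot d(R+\Upsilon)\quad\text{is exact on }\Sigma_* .
\end{equation}
Fix a compact subset of $\Sigma_*$. For all small $\mu$ there are kicks $g,\hat g$ such that
\[
T\hat g\,Tg\ \Theta_{\Phi,R}(\sigma,u,v)=\Theta_{\Phi+\Xi+2(R+\Upsilon),\,R+\Upsilon}(\sigma,-u,-v)
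\]
for $\sigma$ over this set and $(u,v)\in\mathcal D$.
\end{lem}

\begin{proof}
Let $g$ be the focusing kick with $B=\Xi+\Upsilon$ and $\gamma=0$. By \eqref{eq:focus} and \eqref{eq:twist}, after $Tg$ the profile is $(\Phi_1,R+\Xi+\Upsilon)$, where $\Phi_1=\Phi+R+\Xi+\Upsilon$. The form
\[
(\Xi+\Upsilon)\cdot d\Phi-\Xi\cdot d\Phi_1=\Upsilon\cdot d\Phi-\Xi\cdot d(R+\Upsilon)-\tfrac12\,d|\Xi|^2
\]
has a primitive $\gamma$, which is layered. Let $\hat g$ be the focusing kick for the new profile, with $B=-\Xi$ and this $\gamma$. The two displacements of $\sigma$ in \eqref{eq:focus} cancel, and the final profile is the stated one.

Each of the two steps acts on the normal variables by $(u,v)\mapsto(v-u,v-2u)$. The square of this map is $-\mathrm{id}$, and the normal variables stay smaller than $\frac3{20}$ throughout.
\end{proof}

\subsection{Closing up the tube: proof of Theorem \ref{thm:tube}}

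We describe the profiles in one handle and omit the index $i$. The $i$-th component of each function is defined in the $i$-th handle and extended to the rest of $\Sigma$ as a locally constant function. Condition \eqref{eq:exact} can then be checked one component at a time.

Choose four disjoint walls, away from the squares and the bands, each with $\zeta\in[0,3]$.
\begin{itemize}
\item The first two are thin sectors with vertices at $w$ and $\bar w$, with the vertices removed. They cross the outer half of $\mathcal A$, and $\zeta$ increases in the direction of $a$.
\item The other two cross the outer arm and the inner arm. In them $\zeta$ increases along the route junction, outer arm, overpass, inner arm. This is also the positive direction for the cover.
\end{itemize}
Let $c_1(\zeta)$ and $c_2(\zeta)$ be smooth steps from $0$ to $1$, with derivatives supported in $(0,1)$ and in $(2,3)$ respectively. We speak of \emph{type 1} or \emph{type 2} according to whether $c=c_1$ or $c=c_2$ is used. Let $\nu,\bar\nu,\alpha,\beta$ be the closed forms equal to $dc$ in the first, second, third and fourth wall respectively, and to zero elsewhere.

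Let $m$ be a multiple of $4$, to be specified. For $k\in\Z$ define $R$, $\Phi^k$ and $\bar\Phi^k$ by
\[
dR=\alpha,\qquad d\Phi^k=(k+\tfrac12)\alpha-\tfrac12\beta-m\nu,\qquad
d\bar\Phi^k=(k+\tfrac12)\alpha-\tfrac12\beta-m\bar\nu .
\]
All three functions vanish modulo $1$ on the inner half of $\mathcal A$, and the functions $R$ of the two types agree off the walls. The forms have integer periods, and \eqref{eq:floors} holds. So $(\Phi^k,R)$ is a profile on the complement of the points $w_i$, and $(\bar\Phi^k,R)$ is a profile on the complement of the points $\bar w_i$. Adding $R$ to $\Phi^k$ or $\bar\Phi^k$ increases $k$ by one.

Lemma \ref{lem:double} provides three double steps.

\medskip
{\bf (A)} \emph{From $\Phi^k$ of one type to $\Phi^{k+2}$ of the other type, and likewise for $\bar\Phi^k$.} Let $c$ be the current step function and $c^*$ the other one. In each wall $d\Phi^k=\lambda_1dc$ and $dR=\lambda_2dc$, with constants $\lambda_1,\lambda_2$. Take $\Xi=\lambda_1(c^*-c)$ and $\Upsilon=\lambda_2(c^*-c)$ there, and zero off the walls. The form in \eqref{eq:exact} is the differential of $-\frac12\lambda_1\lambda_2(c^*-c)^2$, a function which vanishes off the walls.

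\medskip
{\bf (B)} \emph{From $\Phi^k$ to $\bar\Phi^{k+2}$, on the complement of $a^+$.} There $\nu-\bar\nu=d\chi^+$. Off the walls, $\chi^+$ is the indicator of the part of the outer half of $\mathcal A$ which lies along $a^+$. Take $\Xi=m\chi^+$ and $\Upsilon=0$. The form in \eqref{eq:exact} is $-m\chi^+\alpha=0$.

\medskip
{\bf (C)} \emph{From $\bar\Phi^k$ to $\Phi^{k+2-m}$, on the complement of $a^-$.} The arc $a^-$ crosses the junction. Together with the first three walls it cuts off a region, made of a part of the outer half of $\mathcal A$ and the beginning of the outer arm. Hence $\bar\nu-\nu-\alpha=d\chi^-$, where off the walls $\chi^-$ is the indicator of this region. Take $\Xi=m(\chi^--\frac12)$ and $\Upsilon=0$. Since $m$ is even, $\Xi$ is an integer off the walls, and $\bar\Phi^k+\Xi=\Phi^{k-m}$. In the third wall $\chi^-=1-c$, so
\[
\Xi\,dR=m(\tfrac12-c)\,dc=\tfrac m2\,d(c-c^2).
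\]
The function $c-c^2$ vanishes on both sides of that wall, so \eqref{eq:exact} holds.

\medskip
We next factor the map $S_1$ of Proposition \ref{prop:surface}. Let $Z^1$ and $Z^2$ be the parts $\{0\le\zeta\le1\}$ and $\{2\le\zeta\le3\}$ of the walls of $\Phi^k$. They are disjoint closed subsets of $\Sigma^\circ\setminus\{w_1,\dots,w_d\}$. Take a smooth function $\chi$ on this surface, equal to $0$ near $Z^1$ and to $1$ near $Z^2$.

Let $H_t$ have compact support, and let $\psi^t$ be the flow of $\chi H_t$. The flow of $H_t$ is $\psi^t$ composed with the flow of $((1-\chi)H_t)\circ\psi^t$. For short times the latter Hamiltonian vanishes near $Z^2$. So, subdividing time and inserting identity maps, we write $S_1$ as a product of $2n_1$ Hamiltonian maps. In the order in which they are applied, their Hamiltonians are supported alternately off $Z^1$ and off $Z^2$. In the same way, using the walls of $\bar\Phi^k$, we write $S_2$ as a product of $2n_2$ maps. These factorizations do not involve $m$, and we put
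\[
m=4(n_1+n_2+1).
\]

Start with the tube $\Theta=\Theta_{\Phi^0,R}$ of type 1 over $\ol V$, and proceed as follows.
\begin{enumerate}
\item Apply the factors of $S_1$ by means of \eqref{eq:motion}, following each by the double step (A). The profile is now $\Phi^{4n_1}$, of type 1, and the tube lies over $S_1(\ol V)$.
\item Since $S_1(\ol V)$ misses the arcs $a_i^+$, we may apply (B). The profile becomes $\bar\Phi^{4n_1+2}$.
\item Apply the factors of $S_2$, following each by (A). The profile is now $\bar\Phi^{m-2}$, of type 1, and the tube lies over $S(\ol V)=\ol V$.
\item Since $\ol V$ misses the arcs $a_i^-$, we may apply (C). The profile becomes $\Phi^0$, of type 1, with the original function $R$.
\end{enumerate}
Finitely many profiles and compact sets occur, and none of them depends on $\mu$. So one small $\mu$ serves for all the steps. Each motion \eqref{eq:motion} is merged with the kick that follows it. There are $m/2$ double steps, an even number, so $(u,v)$ returns to its initial value. The whole product therefore takes $\Theta(\sigma,u,v)$ to $\Theta(S\sigma,u,v)$. \qed

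\subsection{From the model to the flow: proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Take the kicks and the embedding $\Theta$ of Theorem \ref{thm:tube}. Choose $\rho$ so that the supports of the kicks and the image of $\Theta$ lie over $B_\rho$. Let $v_0>0$ be the volume of this image modulo integer translations of $r$. All these objects depend only on $d$. Apply Theorem \ref{thm:realization}, and put
\[
U_0=\pi^{-1}\bigl(\Theta(\wt V\times\mathcal D)\bigr),\qquad U=\bigcup_{0\le i<mKN}F^i(U_0).
\]
The union is disjoint. The set $U$ is open, and it is invariant under $F$ and under integer translations of $I$.

The map $(\theta,I)\mapsto(J\theta,JKNI)$ preserves the Haar measure of $\T^{2d}$, so $|U_0|=Av_0$. Since $F$ preserves volume on the quotient by integer translations of $I$,
\[
|U|=mKN\cdot Av_0=mv_0J^{-2}\ge c_d\,\fa .
\]

Put $\fs=(JKN)^{-1}$ and $D=\fs^2/(mKN)$. To a point of $F^i(U_0)$ assign the coordinate $\sigma\in V$ of its preimage in $U_0$. By Theorem \ref{thm:tube} and items 3 and 4 of Theorem \ref{thm:realization},
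\begin{equation}\label{eq:walk}
\bigl|I(t)-I(0)-\fs\,Z_{\lfloor Dt/\fs^2\rfloor}(\sigma)\bigr|\le C\fs\qquad\text{for all }t\ge0,
\end{equation}
where $C$ depends only on $d$.

If the initial condition has an absolutely continuous distribution, then so does $\sigma$. Hence \eqref{eq:walk} and Proposition \ref{prop:surface} show that $U$ is a Brownian set with covariance $D\Gamma$, and they give the law of the iterated logarithm. The positive Lyapunov exponent passes from $S$ to $F$, because $\Theta$ is smooth up to the boundary and $\pi$ is a finite covering.

If the initial condition is uniformly distributed in $U\cap\{I\in[0,1)^d\}$, then $\sigma$ is uniformly distributed in $V$. By \eqref{eq:walk}, $I(s/D)-I(0)$ differs from $\fs Z_{\lfloor s/\fs^2\rfloor}$ by at most $C\fs$. This process converges to the Brownian motion with covariance $\Gamma$ whenever $\fs\to0$, and $\fs\le\delta$.
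\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a smooth function $W$ on $\T$, equal to $q^2/2$ for $|q|\le\frac14$. Let $K$ be the least integer with $(2\pi/K)^2\|W\|_{C^\ell}\le\eps/2$, and put
\[
P=\tfrac12p^2+(2\pi/K)^2W(q).
\]
Consider the ellipse centred at the origin with semiaxes $\frac14$ in $q$ and $\frac\pi{2K}\le\sqrt\eps$ in $p$. On it the time one map of $P$ is linearly conjugate to the rotation by $2\pi/K$. An open sector of this angle satisfies {\bf [H]}, with $\fa=\pi^2/(8K)\asymp\sqrt\eps$. Apply Theorem \ref{thm:disc} with $\delta=\eps/2$. Item 2 follows from the last paragraph of its proof, since $\fs\le\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pendulum}]
By Theorem \ref{thm:disc} it is enough to create a periodic disc by a small perturbation of the pendulum. We do this by cancelling Birkhoff coefficients, in the spirit of \cite{GT}.

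In the given neighbourhood choose a closed orbit with rational frequency $k/l$ and nonzero twist. In action-angle variables $(\vartheta,y)$ near it, the pendulum is $h(y)$, with $h'(0)=k/l$ and $h''(0)\ne0$. Add the term $\pm\epsilon W(\vartheta-kt/l)$, with the sign of $h''(0)$ and with a fixed cutoff in $y$. Here $W$ is $1/l$-periodic and equals $\frac12\vartheta^2+\sum_{i=2}^\ell b_i\vartheta^{2i}$ near $0$. In the rotating frame the system is autonomous, and it has an elliptic equilibrium with frequency $\sqrt{\epsilon|h''(0)|}$.

Its Birkhoff coefficient of order $i$ is a nonzero multiple of $b_i$ plus a function of $b_2,\dots,b_{i-1}$. So we can choose the $b_i$ to make the coefficients of orders $2,\dots,\ell$ vanish. The $b_i$ stay bounded as $\epsilon\to0$: after dividing $y$ by $\sqrt\epsilon$ and the Hamiltonian by $\epsilon$, the system depends smoothly on $\sqrt\epsilon$ and the equilibrium remains nondegenerate in the limit.

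Take a small $\epsilon$ for which the frequency is a rational multiple of $2\pi$. In Birkhoff coordinates the Hamiltonian is a harmonic oscillator plus a remainder vanishing to order $2\ell+1$. Remove the remainder in a tiny disc around the equilibrium and around its translates by multiples of $1/l$. This costs arbitrarily little in $C^\ell$.

An iterate of the time one map is now the identity on an open set. A small disc around a point of this set with the largest minimal period satisfies {\bf [H]}.
\end{proof}

\appendix

\section{Construction of the surface map}\label{app:surface}

We prove Proposition \ref{prop:surface}. We use Thurston's construction of pseudo-Anosov maps \cite{Th}, and we smooth the result by a symplectic blow-up as in \cite{BT}. Besides Moser's theorem on area forms, we use three known facts.
\begin{itemize}
\item[{\bf [F1]}] A pseudo-Anosov map of a closed surface, with the area of its flat structure, is a H\"older factor of a mixing finite Markov chain \cite[Expos\'e 10]{FLP}.
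\item[{\bf [F2]}] For such a chain, the Birkhoff sums of an $\R^d$-valued H\"older function $\psi$ of zero mean satisfy the functional central limit theorem and the law of the iterated logarithm, with some covariance $\Gamma$ \cite{MN}. If $y\cdot\Gamma y=0$, the Birkhoff sums of $y\cdot\psi$ are uniformly bounded \cite{PP}. The functional limit theorem holds for every absolutely continuous probability measure \cite{Zw}.
\item[{\bf [F3]}] A compactly supported symplectic isotopy with zero flux in $H^1_c$ is homotopic, with fixed endpoints, to a compactly supported Hamiltonian isotopy \cite{Ba}.
\end{itemize}

\paragraph{Step 1: a flat surface.}
Let $M$ be a closed oriented surface of genus $d$, and let $a_1,\dots,a_d$ be disjoint simple closed curves with connected complement. Near each $a_i$ draw four parallel \emph{long curves}, coloured red, blue, blue, red in this order, with $a_i$ between the first two. Mark a point $w_i\in a_i$ and a point $w_i^*$ between the last two curves. Mark also a point $o$ away from all these annuli.

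Choose disjoint arcs, with endpoints on the long curves and missing the marked points, which cut the complement of the long curves into discs. Replace each arc by a chain of small circles of alternating colours. Consecutive circles cross twice. Each end circle crosses the corresponding long curve twice and has the opposite colour. Each small circle bounds a disc without marked points.

Add further small circles, each crossing a single long curve twice, until all long curves have the same number $L$ of crossings, with $L$ divisible by $4$. Now curves of the same colour are disjoint, every small circle has $2$ or $4$ crossings, and the complementary regions are discs, each containing at most one marked point.

The dual cell decomposition has one square for each crossing and one vertex in each region. We take the marked points among the vertices. Declare each square to be a unit square, with the red curve horizontal and the blue curve vertical. Then $M$ becomes a flat surface, with holonomy $\pm1$ and cone points at the vertices. Each curve is the core of a cylinder of height $1$ whose circumference divides $L$.

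The shear by $L$ fixes the boundary of such a cylinder pointwise. So the shears of the red cylinders, and those of the blue cylinders, define two homeomorphisms of $M$. Off the vertices they are affine, with derivatives
\[
\begin{pmatrix}1&L\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\L&1\end{pmatrix}.
\]
Their product $S_0$ preserves area, and its derivative has trace $2+L^2$.

Relative to the marked points, the twists along the small circles are isotopic to the identity. Each long curve receives one Dehn twist, with opposite handedness for the two colours. Hence $S_0$ is the endpoint of an isotopy which fixes $o$, carries each $w_i$ once around $a_i$, and carries $w_i^*$ once around a parallel curve in the opposite direction. We orient $a_i$ by the motion of $w_i$.

\paragraph{Step 2: limit theorems.}
Let $\wt M$ be the $\Z^d$-cover defined by the intersection numbers with the $a_i$. It is connected. Every cylinder lifts homeomorphically, so both shears lift to maps which preserve each lifted cylinder. This defines the lift of $S_0$ which fixes the points over $o$.

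Let $R_0:\wt M\to\R^d$ be equivariant, smooth off the vertices and constant near each vertex. The function $\psi=R_0\circ S_0-R_0$ is Lipschitz on $M$. It has zero mean, because for each of the two shears the displacement of $R_0$ has zero integral over each cylinder.

The map $S_0$ lifts to a pseudo-Anosov map of the orientation double cover of the flat structure. This cover is connected, since some cone angles equal $\pi$. By {\bf [F1]} and {\bf [F2]}, $S_0$ is ergodic and the Birkhoff sums of $\psi$ satisfy the required limit theorems, with some covariance $\Gamma$.

Suppose that $y\cdot\Gamma y=0$. The Birkhoff sums of $y\cdot\psi$ are then bounded, so $y\cdot\psi=h\circ S_0-h$ for a bounded measurable function $h$ on $M$. The function $G=y\cdot R_0-h$ on $\wt M$ is invariant. By the ergodic theorem, for both signs and almost everywhere,
\[
\lim_{n\to\infty}\frac1n\sum_{k<n}y\cdot R_0\circ S_0^{\pm k}=G+\bar h,
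\]
where $\bar h$ is the mean of $h$. The forward limit is constant along stable segments, and the backward limit is constant along unstable segments. By Fubini's theorem in flat charts, $G$ is almost everywhere constant on $\wt M$. But the deck transformation $l$ adds $y\cdot l$ to $G$. Hence $y=0$, and $\Gamma$ is positive definite.

\paragraph{Step 3: smoothing.}
Near a vertex let $\varrho$ be half the squared distance to it, and let $\vartheta$ be the angle from a horizontal ray, taken modulo the cone angle. The area form is $d\varrho\wedge d\vartheta$. The two shears are the time one maps of $L\varrho\sin^2\vartheta$ and $-L\varrho\cos^2\vartheta$.

Replace the vertex by a disc $\{-\varrho_0\le\varrho\le0\}$, in which the circle $\varrho=-\varrho_0$ is collapsed to the centre. We call this disc a \emph{hole}. Extend the two Hamiltonians to $\varrho<0$ by the same formulas, and cut them off so that they vanish on a central disc of the hole. Doing this at all vertices, we obtain a smooth closed surface with an area form, and a smooth area preserving map $S$.

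Let $V$ be the complement of the closed holes. The set $V$ is invariant, $S=S_0$ on $V$, and $S$ is the identity on the central discs. The marked points become the centres of their holes.

Item 2 of the proposition follows from Step 2, since two continuous equivariant functions differ by a bounded function. The flat metric is comparable to a smooth metric on compact subsets of $V$. So item 3 follows from the theorems of Oseledets and Poincar\'e.

\paragraph{Step 4: the flux.}
Remove a small open disc around $o$, and call the remaining surface $\Sigma'$. Compose $S$ with a suitable number of area preserving Dehn twists about $\partial\Sigma'$, supported in the central disc of the hole of $o$. Then $S$ is the endpoint of a compactly supported isotopy of the interior of $\Sigma'$, along which $w_i$ and $w_i^*$ move as in Step 1.

Define the mean rotation vector $\mathrm{rot}(S)\in H_1(\Sigma',\R)$ as follows. Its pairing with a closed form is obtained by integrating the form along the track of each point, and then integrating over $\Sigma'$. Extend $R_0$ to the holes by constants. The pairing of $\mathrm{rot}(S)$ with $dR_0$ is $\int_V\psi=0$. Hence $\mathrm{rot}(S)$ is a linear combination of the classes $a_i$.

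Enlarging the central disc of the hole of $w_i$ by an area $b$ adds $b\,a_i$ to $\mathrm{rot}(S)$. Doing the same at $w_i^*$ adds $-b\,a_i$. We can therefore choose the holes so that $\mathrm{rot}(S)=0$.

By Moser's theorem the isotopy is homotopic, with fixed endpoints, to an area preserving one. Its flux is Poincar\'e dual to $\mathrm{rot}(S)$, so it vanishes. By {\bf [F3]} we may take the isotopy Hamiltonian. These homotopies do not change the class of the loop traced by $(w_1,\dots,w_d)$ in the configuration space.

\paragraph{Step 5: the factorization.}
Multiply the area form by a constant, so that $\Sigma'$ and $\Sigma$ have the same area. By the classification of surfaces there is an orientation preserving diffeomorphism $\Sigma\to\Sigma'$ which matches the oriented curves $a_i$ and the points $w_i$. We can choose it to send $a_i^-$ into the central disc of the hole of $w_i$, and to preserve area near these arcs. By Moser's theorem it is isotopic, relative to the arcs, to an area preserving diffeomorphism. We use the latter to identify $\Sigma'$ with $\Sigma$. The two $\Z^d$-covers agree, for a suitable choice of the signs of the intersection numbers. Now $S$ fixes the arcs $a_i^-$ pointwise, and $\ol V$ misses them.

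Let $\Rot^s$ be a Hamiltonian flow, supported near the circles $a_i$, which rotates each of them with unit speed. The map $\Rot^{-1}S$ is the endpoint of a Hamiltonian isotopy along which $(w_1,\dots,w_d)$ traces a contractible loop. Evaluation at $(w_1,\dots,w_d)$ is a fibration of the group of compactly supported Hamiltonian diffeomorphisms over the configuration space. Hence $\Rot^{-1}S$ is also the endpoint of a Hamiltonian isotopy which fixes the points $w_i$. During this isotopy the image of $\ol V$ avoids these points. Its final position $V_1$ avoids the arcs $a_i^-$, which $\Rot^{-1}S$ fixes.

Continue the isotopy by $\Rot^s$, $0\le s\le1$, so that it ends at $S$. The set $\Rot^s(V_1)$ avoids the arc $[\frac12+s,1+s]$ of each $a_i$. This arc contains $w_i$ for $s\le\frac12$, equals $a_i^+$ for $s=\frac12$, and contains $\bar w_i$ for $s\ge\frac12$.

Let $S_1$ be given by the whole isotopy up to $s=\frac12$, with its Hamiltonian cut off near the points $w_i$. Let $S_2$ be given by the remaining part, with its Hamiltonian cut off near the points $\bar w_i$. These maps satisfy item 1. \qed

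\section{Two auxiliary lemmas}\label{app:aux}

We use the notation \eqref{eq:O}. A bar denotes the average over $t\in[0,1]$.

\begin{lem}\label{lem:average}
If $H=\OO(n^{-k})$ with $k\ge1$, then $[H]=[H^*]$ for some $H^*=\bar H+\OO(n^{-2k})$.
\end{lem}

\begin{proof}
Put $W_t=\int_0^t(H_s-\bar H)\,ds$, and let $[W_t]$ be the time one map of the autonomous Hamiltonian $W_t$. Since $W_0=W_1=0$, the path $t\mapsto[W_t]$ is a loop based at the identity. It is generated by
\[
K_t=\int_0^1(H_t-\bar H)\circ[-sW_t]\,ds=H_t-\bar H+\OO(n^{-2k}).
\]
Let $\Phi_H^t$ be the flow of $H$. The path $[W_t]^{-1}\circ\Phi_H^t$ ends at $[H]$. It is generated by $H_t^*=(H_t-K_t)\circ[W_t]=\bar H+\OO(n^{-2k})$. None of these functions depends on $r$.
\end{proof}

\begin{lem}\label{lem:ridge}
Let $Q(x,\ph)=\OO(n^{-k})$ be autonomous and supported over a fixed disc. There are functions $h_j(X,\ph)=\OO(n^{-k-1})$, $0\le j<n$, such that over every fixed disc
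\[
\sum_{j=0}^{n-1}h_j(x\cdot\mathbf e_j,\ph)=Q(x,\ph)+\OO(n^{-k-1}).
\]
\end{lem}

\begin{proof}
Let $\widehat Q$ be the Fourier transform in $x$, and let $\mathbf e(\vartheta)=(\cos\vartheta,\sin\vartheta)$. Put
\[
g(\vartheta,X,\ph)=\frac1{4\pi^2}\operatorname{Re}\int_0^\infty\widehat Q(\lambda\mathbf e(\vartheta),\ph)\,e^{i\lambda X}\lambda\,d\lambda .
\]
The functions $n^k\widehat Q$ are bounded in the Schwartz class, so $g$ and all its derivatives are $\OO(n^{-k})$. Fourier inversion in polar coordinates gives
\[
Q(x,\ph)=\int_0^{2\pi}g\bigl(\vartheta,x\cdot\mathbf e(\vartheta),\ph\bigr)\,d\vartheta .
\]
Take $h_j=\frac{2\pi}n\,g(\frac{2\pi j}n,\cdot,\cdot)$. The sum in the statement is a Riemann sum for this integral. For bounded $x$ its error is $\OO(n^{-k-1})$, together with all derivatives.
\end{proof}

\begin{thebibliography}{GKMR}

\bibitem[Ar]{Ar} V.~I. Arnold, Instability of dynamical systems with several degrees of freedom, \emph{Soviet Math. Dokl.} 5 (1964).

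\bibitem[Ba]{Ba} A. Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, 1997.

\bibitem[BCI]{BCI} D. Burago, D. Chen, S. Ivanov, Flexibility of sections of nearly integrable Hamiltonian systems, arXiv:2009.11651.

\bibitem[BGH]{BGH} P. Berger, N. Gourmelon, M. Helfter, Every diffeomorphism is a total renormalization of a close to identity map, arXiv:2210.09064.

\bibitem[Bo]{Bo} A. Bounemoura, Positive measure of KAM tori for finitely differentiable Hamiltonians, arXiv:1812.03067.

\bibitem[BT]{BT} P. Berger, D. Turaev, On Herman's positive entropy conjecture, \emph{Adv. Math.} 349 (2019).

\bibitem[BT2]{BT2} P. Berger, D. Turaev, Generators of groups of Hamiltonian maps, arXiv:2210.14710.

\bibitem[CG]{CG} M. Capi\'nski, M. Gidea, Arnold diffusion, quantitative estimates, and stochastic behavior in the three-body problem, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem[CGK]{CGK} O. Castej\'on, M. Guardia, V. Kaloshin, Random iteration of cylinder maps and diffusive behavior away from resonances, arXiv:1705.09571.

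\bibitem[Ch]{Ch} B.~V. Chirikov, A universal instability of many-dimensional oscillator systems, \emph{Phys. Rep.} 52 (1979).

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach, V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[GKMR]{GKMR} M. Guardia, V. Kaloshin, P. Mart\'in, P. Rold\'an, Stochastic behavior along mean motion resonances in the restricted planar 3-body problem, arXiv:2603.19894.

\bibitem[GKZ]{GKZ} M. Guardia, V. Kaloshin, J. Zhang, A second order expansion of the separatrix map for trigonometric perturbations of a priori unstable systems, \emph{Comm. Math. Phys.} 348 (2016).

\bibitem[GT]{GT} V. Gelfreich, D. Turaev, Universal dynamics in a neighborhood of a generic elliptic periodic point, \emph{Regul. Chaotic Dyn.} 15 (2010).

\bibitem[KZZ]{KZZ} V. Kaloshin, J. Zhang, K. Zhang, Normally hyperbolic invariant laminations and diffusive behaviour for the generalized Arnold example away from resonances, arXiv:1511.04835.

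\bibitem[LMS]{LMS} L. Lazzarini, J.-P. Marco, D. Sauzin, Measure and capacity of wandering domains in Gevrey near-integrable exact symplectic systems, \emph{Mem. Amer. Math. Soc.} 257 (2019), no.~1235.

\bibitem[MN]{MN} I. Melbourne, M. Nicol, A vector-valued almost sure invariance principle for hyperbolic dynamical systems, \emph{Ann. Probab.} 37 (2009).

\bibitem[MS1]{MS1} J.-P. Marco, D. Sauzin, Stability and instability for Gevrey quasi-convex near-integrable Hamiltonian systems, \emph{Publ. Math. IH\'ES} 96 (2003).

\bibitem[MS2]{MS2} J.-P. Marco, D. Sauzin, Wandering domains and random walks in Gevrey near-integrable systems, \emph{Ergodic Theory Dynam. Systems} 24 (2004).

\bibitem[Pa]{Pa} J. Paradela, Non-local ergodic measures in symplectic dynamics, arXiv:2611.27429.

\bibitem[Po]{Po} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets, \emph{Comm. Pure Appl. Math.} 35 (1982).

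\bibitem[PP]{PP} W. Parry, M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

\bibitem[Th]{Th} W. Thurston, On the geometry and dynamics of diffeomorphisms of surfaces, \emph{Bull. Amer. Math. Soc.} 19 (1988).

\bibitem[Tu]{Tu} D. Turaev, Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps, \emph{Nonlinearity} 16 (2003).

\bibitem[Zw]{Zw} R. Zweim\"uller, Mixing limit theorems for ergodic transformations, \emph{J. Theoret. Probab.} 20 (2007).

\end{thebibliography}

\end{document}
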